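\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amssymb,mathrsfs,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\U}{\mathcal U}
\newcommand{\sH}{\mathscr H}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Primariness of Haar system Hardy spaces]
{Primariness and optimal factorization in Haar system Hardy spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lechner and Speckhofer proved that every Haar system Hardy space
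$Y\ne C(\Delta)$ has the primary factorization property. They deduced that
$\ell^p(Y)$ is primary for $p<\infty$ and, under a curvature assumption, for
$p=\infty$. We remove this assumption and find the optimal factorization
constants. We then show that $Y$ itself need not be primary: there is a
reflexive rearrangement-invariant function space on $[0,1]$ which is the direct
sum of two subspaces, neither of them isomorphic to the whole space. The same
construction gives a reflexive space with a symmetric basis which is not
primary. The summands are distinguished by the index of a Toeplitz operator on
the three-dimensional sphere.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Banach space $E$ is \emph{primary} if in every decomposition $E=F\oplus G$,
one of the summands is isomorphic to $E$. The first examples, $c_0$ and
$\ell^p$, come from the 1960 work of A.~Pe{\l}czy\'nski~\cite{P}. P.~Enflo and
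B.~Maurey~\cite{Ma} added the spaces $L^p$, $1\le p<\infty$. The method of
D.~Alspach, P.~Enflo and E.~Odell~\cite{AEO} then showed that a separable
rearrangement-invariant (r.i.) space $X$ on $[0,1]$ is primary whenever its Boyd
indices satisfy $p_X>1$ and $q_X<\infty$; see \cite{JMST} and
\cite[Theorem~2.d.11]{LT}.

These proofs have two steps. One first finds a complemented copy of $E$ in $F$
or in $G$. Pe{\l}czy\'nski's decomposition method then turns this into an
isomorphism, using a relation such as $E\sim\ell^p(E)$ or $E\sim E(\ell^2)$. The
first step is known in much greater generality than the second. For example,
P.~G.~Casazza and B.-L.~Lin~\cite{CL} carried it out for spaces with a symmetric
basis, but obtained primariness only in special cases.

The first step is usually stated for operators. We say that $I_E$ \emph{factors
through $T$ with constant $C^+$} if for every $\eta>0$, there are operators $A,B$
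with $ATB=I_E$ and $\|A\|\|B\|\le C+\eta$.

\begin{dfn}
The space $E$ has the \emph{$C$-primary factorization property} if for every
operator $T$ on $E$, the identity factors through $T$ or through $I_E-T$ with
constant $C^+$.
\end{dfn}

R.~Lechner and T.~Speckhofer~\cite{LS} completed the first step for all Haar
system Hardy spaces $Y\ne C(\Delta)$. This class contains $H^1$ and every
separable r.i.\ space on $[0,1]$. By \cite[Theorem~3.1]{LS}, the spaces $Y$ and
$\ell^p(Y)$, $p<\infty$, have the $4$-primary factorization property, and so does
$\ell^\infty(Y)$ if $Y$ is asymptotically curved. Hence these sums are primary.
Recently, A.~Acuaviva~\cite{A} transferred the uniform primary factorization
property from a Banach space $Y$ to $c_0(Y)$ and $\ell^\infty(Y)$, provided that
$Y$ has finite cotype or $Y\sim\ell^p(Y)$ for some $p<\infty$. The primariness of
$\ell^\infty(L^1)$ is due to P.~F.~X.~M\"uller~\cite{Mu}. We refer to \cite{AK}
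for a survey. None of these results decides whether $Y$ itself is always primary.

In this paper, we first treat all of the above sums without additional
assumptions on $Y$, and with optimal constants. Our principal result is that the
remaining question has a negative answer, even for reflexive r.i.\ spaces.

We now outline the construction of the counterexample $X$. We start from a
sequence of r.i.\ norms, each of which mainly detects functions living on a
prescribed collection of scales. They are combined by the diagonal method of
W.~J.~Davis~\cite{Da} (see also \cite{JMST}). The outer norm is defined by a
coding argument, in the manner of B.~Maurey and H.~P.~Rosenthal~\cite{MR} and
W.~T.~Gowers~\cite{G1}. It forces every operator on $X$ to be asymptotically
bounded in each of the given norms separately. An ultrapower then yields a
representation of the algebra $\B(X)$ on a Hilbert space. We choose the norms so
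that this representation commutes, modulo compact operators, with a fixed
unitary operator. Compressing the unitary assigns an integer to every projection
on $X$, and this integer depends only on the isomorphism type of the range. It
is $0$ for the identity and $-2$ for a projection built from the Szeg\H{o}
projection of the sphere in $\C^2$.

Index invariants of Banach spaces go back to A.~Douady~\cite{Do}. The first
counterexample to the Schroeder--Bernstein problem is due to Gowers~\cite{G2},
and Gowers and Maurey~\cite{GM} used the $K$-theory of $\B(X)$ to construct
further ones. Their spaces have few operators. Here, the invariant has to be
compatible with all rearrangements and conditional expectations.

\section{Notation and basic definitions}

Banach spaces are real unless they are explicitly complexified. We write
$\B(E)$ for the algebra of bounded operators on $E$, and $[S,T]=ST-TS$. The
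symbol $\E$ denotes the average over independent signs $(\varepsilon_k)$.

\subsection{Haar system Hardy spaces}
We follow \cite{LS}. Let $\D$ be the set of dyadic intervals in $[0,1)$, and let
$\D_n$ consist of those of length $2^{-n}$. The halves of $I\in\D$ are $I^+$ and
$I^-$. We put $h_I=\chi_{I^+}-\chi_{I^-}$ and $r_n=\sum_{I\in\D_n}h_I$. The union
of a collection $\mathcal A\subset\D$ is denoted by $\mathcal A^*$.

Let $\|\cdot\|_X$ be a norm on the dyadic step functions which depends only on
the distribution of $|x|$ and satisfies $\|\chi_{[0,1)}\|_X=1$. Let
$(r_I)_{I\in\D}$ be a family of Rademacher functions which are either all equal
or independent. The associated \emph{Haar system Hardy space} $Y$ is the
completion of $\operatorname{span}\{h_I:I\in\D\}$ under
\begin{equation}\label{eq:Y}
\Bigl\|\sum_Ia_Ih_I\Bigr\|_Y
=\Bigl\|s\mapsto\int_0^1\Bigl|\sum_Ir_I(u)a_Ih_I(s)\Bigr|\,du\Bigr\|_X .
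\end{equation}
The Haar system is a basis of $Y$. Step functions act on $Y$ by integration,
and $\|h_I\|_Y\le1$, $\|h_I\|_{Y^*}\le1$. If the $r_I$ are all equal, then $Y$ is
the mean-zero hyperplane of the completion $X$, and $Y\sim X$ by
\cite[Proposition~4.10]{LS}.

Throughout, $Y$ and $Y_k$ denote Haar system Hardy spaces \emph{in which
$(r_n)$ is weakly null}. This excludes only the case where the $r_I$ are equal
and $X=C(\Delta)$; see \cite[Section~3]{LS}.

\subsection{Additional definitions}
An operator $T$ on a sum of spaces $Y_k$ has matrix entries
$T_{kl}\colon Y_l\to Y_k$. We regard $Y$ as a sum with one term.

\begin{dfn}
The operator $T$ has \emph{$\delta$-large diagonal} if
$|\langle h_I,T_{kk}h_I\rangle|\ge\delta|I|$ for all $k$ and $I$. It has
\emph{$\delta$-large positive diagonal} if this holds without the absolute value.
\end{dfn}

A Banach lattice satisfies a \emph{lower $q$-estimate} if
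$(\sum\|x_s\|^q)^{1/q}\le C\|\sum x_s\|$ for all finite disjoint families, and an
\emph{upper $p$-estimate} if $\|\sum x_s\|\le C(\sum\|x_s\|^p)^{1/p}$. We use the
same terms for lattice seminorms.

\section{Main results}

Our first two theorems sharpen Theorems~3.1 and~3.2 of \cite{LS}.

\begin{thm}\label{thm:A}
Let $E$ be $Y$, $c_0(Y)$, or $\ell^p(Y)$ for some $1\le p\le\infty$. For every
$T\in\B(E)$ and $\eta>0$, there are a scalar $c$ and contractions $A,B\in\B(E)$
such that
\[
AB=I_E\qquad\text{and}\qquad\|ATB-cI_E\|\le\eta .
\]
Consequently, $E$ has the $2$-primary factorization property, and the spaces
$c_0(Y)$ and $\ell^p(Y)$, $1\le p\le\infty$, are primary.
\end{thm}

\begin{thm}\label{thm:B}
Let $E$ be one of the following spaces:
\begin{enumerate}[(i)]
\item $Y$;
\item $c_0((Y_k)_k)$, or $\ell^p((Y_k)_k)$ for some $1\le p<\infty$;
\item $\ell^\infty(Y)$.
\end{enumerate}
If $T\in\B(E)$ has $\delta$-large diagonal, then $I_E$ factors through $T$ with
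constant $(1/\delta)^+$.
\end{thm}

The constants in \cite{LS} are $4$ and $4/\delta$. The operators $\frac12I_E$
and $\delta I_E$ show that $2$ and $1/\delta$ are optimal. Next, we show that the
last assertion of Theorem~\ref{thm:A} does not extend to $E=Y$.

\begin{thm}\label{thm:C}
Let $q>2$, and let $\Omega$ be $[0,1)$ with Lebesgue measure or $\N$ with counting
measure. There is a separable reflexive r.i.\ space $X$ on $\Omega$ which
satisfies a lower $q$-estimate and has the following properties:
\begin{enumerate}[(i)]
\item There is a projection on $X$ such that neither its range nor its kernel is
isomorphic to $X$.
\item The space $X$ has continuum many pairwise non-isomorphic complemented
subspaces, each of which contains a complemented copy of $X$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:C}
\leavevmode
\begin{enumerate}[(i)]
\item There is a Haar system Hardy space which has the $2$-primary factorization
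property but is not primary.
\item Neither $p_X>1$ nor $q_X<\infty$ alone implies that a separable r.i.\ space
$X$ on $[0,1]$ is primary.
\item There is a reflexive space with a $1$-symmetric basis which is not primary.
\end{enumerate}
\end{cor}

All these statements are proved in Section~\ref{sec:proofs}. The proof of
Theorem~\ref{thm:C} is independent of Section~\ref{sec:diag}.

\begin{rem}
The catalogue of primary spaces in \cite{AK} lists reflexive spaces with a
symmetric basis, with a reference to a 1992 thesis of Y.-H.~Lin. We have not seen
this thesis. Corollary~\ref{cor:C}(iii) contradicts the entry as a statement
about primariness. It does not affect the factorization property recorded there.
\end{rem}

\begin{rem}
We do not know whether $Y$ is always primary when the $r_I$ in \eqref{eq:Y} are
independent. Also, Theorem~\ref{thm:B} does not cover $\ell^\infty$-sums of
different spaces $Y_k$, which are treated in \cite{LS} under a curvature
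assumption.
\end{rem}

\section{Diagonalization on sums of Haar system Hardy spaces}\label{sec:diag}

Let $\B_I$, $I\in\D$, be mutually disjoint finite collections, each consisting of
pairwise disjoint dyadic intervals. Put $\tilde h_I=\sum_{K\in\B_I}\theta_Kh_K$
with signs $\theta_K$. This system is \emph{$(\varkappa_I)$-faithful} if
\[
\B_{I^\pm}^*\subset\{\tilde h_I=\pm1\}\qquad\text{and}\qquad
|\B_{I^\pm}^*|\ge\tfrac12\varkappa_I|\B_I^*|,\qquad I\in\D .
\]
It is \emph{faithful} if moreover $\B_{[0,1)}^*=[0,1)$ and all $\varkappa_I=1$. Its
associated operators are
\[
Bx=\sum_I\frac{\langle h_I,x\rangle}{|I|}\tilde h_I,\qquad
Ax=\sum_I\frac{\langle\tilde h_I,x\rangle}{|\B_I^*|}h_I .
\]
For a finite union $\Gamma$ of dyadic intervals, put
$r_n^\Gamma(\theta)=\sum_{K\in\D_n,\,K\subset\Gamma}\theta_Kh_K$. We need
Theorem~7.3, Lemma~10.3 and Theorem~3.6 of \cite{LS} in the following form.

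\begin{pro}[\cite{LS}]\label{pro:LS}
\leavevmode
\begin{enumerate}[(i)]
\item If $0<\varkappa_I\le1$ and $\sigma=\sum_I(1-\varkappa_I)<1$, then $AB=I_Y$,
$\|B\|\le1$ and $\|A\|\le|\B_{[0,1)}^*|^{-1}(1+3\sigma)/(1-\sigma)$.
\item For $y\in Y$ and $y^*\in Y^*$, both $\langle r_n^\Gamma(\theta),y\rangle$ and
$\langle y^*,r_n^\Gamma(\theta)\rangle$ tend to $0$ as $n\to\infty$, uniformly in
$\theta$.
\item Let $D\in\B(Y)$ be diagonal with respect to the Haar system, let $c$ be a
cluster point of $(\langle r_n,Dr_n\rangle)_n$, and let $\eta>0$. Then there are
contractions $A,B$ with $AB=I_Y$ and $\|ADB-cI_Y\|\le\eta$.
\end{enumerate}
\end{pro}

In \cite{LS}, a factor $2$ is lost by restricting to a set on which the diagonal
has constant sign. We avoid this loss by changing signs before we apply the
construction of Gamlen and Gaudet~\cite{GG}.

\begin{lem}\label{lem:sign}
Let $T\in\B(Y)$ have $\delta$-large diagonal, and let $\eta>0$. There are
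$A,B\in\B(Y)$ with $\|A\|\le1+\eta$ and $\|B\|\le1$ such that $ATB$ has
$\delta$-large positive diagonal.
\end{lem}

\begin{proof}
Fix $0<\rho<1/16$. Let $S_\pm$ be the set of points lying in infinitely many $K$
with $\pm\langle h_K,Th_K\rangle\ge\delta|K|$. Then $S_+\cup S_-=[0,1)$. Choose $N$
and a union $\Gamma$ of intervals in $\D_N$ with
$|\Gamma\mathbin\triangle S_+|\le\rho$. Put $g=2\chi_\Gamma-1$ and
\[
\mathcal A=\{K\in\D:|K|\le2^{-N},\ \langle h_K,T(gh_K)\rangle\ge\delta|K|\}.
\]
The set $S$ of points lying in infinitely many members of $\mathcal A$ contains
the complement of $\Gamma\mathbin\triangle S_+$. Thus $|S|\ge1-\rho$.

We construct $(\tilde h_I)$ inductively. Put $\Gamma_{[0,1)}=[0,1)$ and
$\Gamma_{I^\pm}=\{\tilde h_I=\pm1\}$. The sets
$\{K\in\mathcal A:K\subset\Gamma_I,\ |K|\le2^{-n}\}^*$ decrease to $\Gamma_I\cap S$.
Hence there is a finite collection $\B_I\subset\mathcal A$ of disjoint
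subintervals of $\Gamma_I$, shorter than all intervals used before, with
$|\B_I^*\mathbin\triangle(\Gamma_I\cap S)|\le\rho|I|^3$. By averaging, we can
choose the signs such that
$\langle\tilde h_I,T(g\tilde h_I)\rangle\ge\delta|\B_I^*|$.

We have $|\B_{I^\pm}^*|\ge\frac12|\B_I^*|-2\rho|I|^3$. So the numbers
$t_I=|\B_I^*|/|I|$ satisfy $t_{[0,1)}\ge1-2\rho$ and $t_{I^\pm}\ge t_I-4\rho|I|^2$,
whence $t_I\ge1-8\rho\ge\frac12$. The system is therefore $(\varkappa_I)$-faithful
with $\varkappa_I=1-8\rho|I|^2$, and $\sigma=16\rho$. Let $A$ and $\tilde B$ be its
associated operators, and put $Bx=g\cdot\tilde Bx$. Since $g$ is constant on each
$K\in\mathcal A$, formula \eqref{eq:Y} gives $\|Bx\|=\|\tilde Bx\|$. The operator
$ATB$ has $\delta$-large positive diagonal. For small $\rho$,
Proposition~\ref{pro:LS}(i) gives the norm estimates.
\end{proof}

The next proof combines diagonalization along faithful systems
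(cf.~\cite{LMMS,S}) with the almost disjoint sets of R.~Whitley~\cite{W}.

\begin{pro}\label{pro:diag}
Let $E$ be as in Theorem~\ref{thm:B}, and let $T\in\B(E)$ and $\eta>0$. There are
contractions $A,B\in\B(E)$ with $AB=I_E$ and a bounded scalar sequence $(c_k)$
such that $\|ATB-\diag(c_kI_{Y_k})\|\le2\eta$. If $T$ has $\delta$-large positive
diagonal, we can achieve $c_k\ge\delta$ for all $k$.
\end{pro}

\begin{proof}
\emph{Step 1.} We first arrange that
\begin{equation}\label{eq:matrix}
\langle h_I,(Tx)_k\rangle=\sum_l\langle h_I,T_{kl}x_l\rangle,
\qquad x\in E,\ I\in\D,\ k\in\N .
\end{equation}
This is automatic unless $E=\ell^\infty(Y)$. In that case, the series converges
absolutely, and the difference $\varphi_{k,I}(x)$ of the two sides is a bounded
functional which vanishes on finitely supported sequences. Take an uncountable
family of infinite subsets of $\N$ with finite pairwise intersections. For
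distinct members $M_1,\dots,M_n$, we have
\[
\sum_{i=1}^n\bigl\|\varphi_{k,I}|_{\ell^\infty(M_i,Y)}\bigr\|\le\|\varphi_{k,I}\|,
\]
because the $M_i$ become disjoint after removing a finite set. So each
$\varphi_{k,I}$ is non-zero on only countably many of these subspaces, and some
$\ell^\infty(M,Y)$ is annihilated by all of them. We replace $T$ by its compression
to this subspace, which is isometric to $E$.

\emph{Step 2.} Enumerate the pairs $(k,I)$ by numbers $\iota(k,I)\ge1$, such that
$(k,I)$ precedes $(k,I^\pm)$. In this order, we choose
$\hat h_{k,I}=r_n^\Gamma(\theta)$. Here, $\Gamma=[0,1)$ if $I=[0,1)$, and
$\Gamma=\{\hat h_{k,J}=\pm1\}$ if $I=J^\pm$. By Proposition~\ref{pro:LS}(ii), taking
$n$ sufficiently large at every stage ensures, for any choice of signs, that
\begin{equation}\label{eq:off}
|\langle\hat h_{k,I},T_{kl}\hat h_{l,J}\rangle|
\le\eta\,2^{-\iota(k,I)-\iota(l,J)}|I||J|,\qquad(k,I)\ne(l,J).
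\end{equation}
If $T$ has $\delta$-large positive diagonal, we choose $\theta$ by averaging such
that $\langle\hat h_{k,I},T_{kk}\hat h_{k,I}\rangle\ge\delta|I|$.

Each system $(\hat h_{k,I})_I$ is faithful. Let $A_k,B_k$ be its associated
contractions, and put $\hat A=\diag(A_k)$ and $\hat B=\diag(B_k)$. By
\eqref{eq:matrix} and \eqref{eq:off}, we have $\hat AT\hat B=\diag(D_k)+S$. Here,
$S$ is a series of rank-one operators whose norms sum to at most $\eta$, and
\[
D_kh_I=|I|^{-1}\langle\hat h_{k,I},T_{kk}\hat h_{k,I}\rangle h_I .
\]
In particular, $\|D_k\|\le\|T\|+\eta$. Now apply Proposition~\ref{pro:LS}(iii) to
each $D_k$ and compose. In the positive case, $\langle r_n,D_kr_n\rangle\ge\delta$
for all $n$, so $c_k\ge\delta$.
\end{proof}

\section{A projection with non-zero index}

We identify bounded sequences with diagonal operators on $\ell^2$. A real operator
$S$ acts on $\ell^2\otimes\C^2$ as $S\otimes I$. A bounded sequence of complex
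$2\times2$ matrices acts on this space coordinatewise. The following proposition
is a real, discrete version of a classical Toeplitz index computation~\cite{C,V}.

\begin{pro}\label{pro:P}
There are an orthogonal projection $P$ on the real space $\ell^2$ and a sequence
$\Theta=(\Theta(v))_{v\in\N}$ of unitary $2\times2$ matrices such that:
\begin{enumerate}[(i)]
\item $[\psi,P]$ is compact whenever $\psi$ is the real or imaginary part of an
entry of $\Theta$;
\item the compression of $\Theta$ to $P(\ell^2)\otimes\C^2$ is Fredholm of index
$-2$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $\mathbb S$ be the unit sphere of $\C^2$ with its invariant probability
measure. Let $H^2(\mathbb S)$ be the closure of the holomorphic polynomials in the
complex space $L^2(\mathbb S)$. The orthogonal projection onto $H^2(\mathbb S)$
commutes modulo compact operators with multiplication by every continuous
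function~\cite{C}. Hence, the compression $T_\vartheta$ of the unitary symbol
\[
\vartheta(z)=\begin{pmatrix}z_1&z_2\\-\bar z_2&\bar z_1\end{pmatrix}
\]
to $H^2(\mathbb S)^2$ is Fredholm.

Let $\mathcal P_d$ be the space of homogeneous holomorphic polynomials of degree
$d$, with $\mathcal P_{-1}=\{0\}$. For $d\ge0$, the operator $T_\vartheta$ maps
$\mathcal P_d\oplus\mathcal P_d$ into $\mathcal P_{d+1}\oplus\mathcal P_{d-1}$, and
both spaces have dimension $2d+2$. The former spaces decompose $H^2(\mathbb S)^2$
orthogonally. The latter decompose the orthogonal complement of
$\mathcal P_0\oplus\{0\}$. Thus, $T_\vartheta$ has index $-1$.

We have $\bar\vartheta=F\vartheta F^{-1}$ for
$F=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Taking complex
conjugates, we see that the compression of $\vartheta$ to
$\overline{H^2(\mathbb S)}{}^{\,2}$ also has index $-1$. Let $P$ be the orthogonal
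projection onto $H^2(\mathbb S)+\overline{H^2(\mathbb S)}$. These two summands are
orthogonal apart from the constants. So $P$ commutes with continuous functions
modulo compact operators, and the corresponding compression of $\vartheta$ has
index $-2$. Moreover, $P$ maps real functions to real functions.

It remains to choose a basis. Take a refining sequence of finite Borel partitions
$\mathcal Q_0=\{\mathbb S\},\mathcal Q_1,\dots$ whose mesh tends to $0$. For each
cell of $\mathcal Q_k$, take an orthonormal basis of the real mean-zero
$\mathcal Q_{k+1}$-measurable functions supported in that cell. Together with the
constant function, these form an orthonormal basis $(e_v)$ of the real space
$L^2(\mathbb S)$. Pick a point $\zeta(v)$ in the cell belonging to $e_v$. If $f$ is
constant on the cells of $\mathcal Q_k$, then $fe_v=f(\zeta(v))e_v$ for all but
finitely many $v$. By uniform approximation, multiplication by a continuous $f$ is
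a compact perturbation of $\diag(f(\zeta(v)))$. Put $\Theta(v)=\vartheta(\zeta(v))$.
\end{proof}

We fix $P$ and $\Theta$ from now on. As $l\to\infty$, the commutators
$[\chi_{\{1,\dots,l\}},P]$ tend to $0$ weakly in the space of compact operators.
As in \cite{Ar}, convex combinations yield finitely supported sequences
$u_j\colon\N\to[0,1]$ with
\begin{equation}\label{eq:u}
u_j=1\text{ on }\{1,\dots,j\}\qquad\text{and}\qquad\|[u_j,P]\|\le4^{-j}.
\end{equation}

\begin{lem}\label{lem:weights}
There is a countable set $\mathcal W$ of strictly positive null sequences such
that:
\begin{enumerate}[(i)]
\item $\|wPa\|_2\le2\|wa\|_2$ for all $w\in\mathcal W$ and $a\in\ell^2$;
\item if $\phi$ is a bounded real sequence with $\|e^\phi Pe^{-\phi}\|<2$, then
$e^\phi$ is the pointwise limit of a uniformly bounded sequence in $\mathcal W$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal W$ be a countable $\|\cdot\|_\infty$-dense subset of the set of all
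strictly positive null sequences which satisfy the inequality in (i). Put
$\rho_j=(1+u_j)/2$, so that $\|\rho_jP\rho_j^{-1}-P\|\le4^{-j}$. For $k\ge l$, let
$d_{l,k}=e^\phi\rho_l\cdots\rho_{k-1}$. With $C=e^{2\|\phi\|_\infty}$, we have
$\|d_{l,k}\|\|d_{l,k}^{-1}\|\le C2^{k-l}$. Telescoping gives
\[
\|d_{l,k}Pd_{l,k}^{-1}\|\le\|e^\phi Pe^{-\phi}\|+C\sum_{j\ge l}2^{j-l}4^{-j}\le2
\]
if $l$ is large. The pointwise limit $w_l=\lim_kd_{l,k}$ is a strictly positive
null sequence. For large $l$, it satisfies the inequality in (i) by dominated
convergence. Finally, $w_l\le e^\phi$, with equality on $\{1,\dots,l\}$.
\end{proof}

\section{A rigid sequence space}

We now construct the outer norm. It need not have any hereditary properties, so a
single layer of the coding from \cite{MR,G1} is enough.

\begin{pro}\label{pro:Z}
There is a Banach lattice $Z$ of sequences, with the unit vectors $(e_\alpha)$ as
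a normalized basis, such that:
\begin{enumerate}[(i)]
\item $Z$ satisfies a lower $2$-estimate and an upper $p_1$-estimate for some
$p_1>1$, both with constant $1$. Its unit ball is closed under pointwise limits.
\item Let $(\alpha_k)_{k\in\N}$ be distinct indices, and let $(z_k)_{k\in\N}$ be
disjoint vectors in the unit ball of $Z$ which vanish at every $\alpha_l$. For
each $\eta>0$, there is a finitely supported sequence $c\ge0$ with
\[
\Bigl\|\sum_kc_ke_{\alpha_k}\Bigr\|_Z=1,\qquad
\Bigl\|\sum_kc_kz_k\Bigr\|_Z\le\eta,\qquad\|c\|_{3/2}\le\eta .
\]
\end{enumerate}
\end{pro}

\begin{proof}
Fix $1<p_1<p_2<\dots<3/2$. Choose integers $1=L_0<L_1<\dots$ such that
\begin{equation}\label{eq:L}
L_{j-1}^2\theta_j\le4^{-j},\qquad\text{where }\theta_j=L_j^{1/p_{j+1}-1/p_j}.
\end{equation}
Consider all tuples $(d,F_1,\dots,F_l)$, where $d$ is odd, $l\ge0$, and the $F_i$
are finite subsets of $\N$. Let $\sigma$ be an injection from these tuples to the
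even integers with $\sigma(d,F_1,\dots,F_l)>d$. A sequence $(F_l)_{l=1}^{L_d}$ of
disjoint sets is \emph{$d$-special} if
\[
\#F_l=L_{j_l},\qquad\text{where }j_l=\sigma(d,F_1,\dots,F_{l-1}).
\]
Note that the numbers $j_l$ are distinct. For even $j$ and odd $d$, define
\[
\nu_j(z)=\sup_{\#F\le L_j}\|z\chi_F\|_{p_j},\qquad
\nu_d(z)=\sup_{(F_l)\ d\text{-special}}
\Bigl(\sum_l\|z\chi_{F_l}\|_{p_{j_l}}^{p_d}\Bigr)^{1/p_d}.
\]
Put $\nu=\sup_i\nu_i$ and $\nu_{>j}=\sup_{i>j}\nu_i$. Every $\nu_i$ satisfies an
upper $p_i$-estimate with constant $1$. Hence $\nu_{>j}$ satisfies an upper
$p_{j+1}$-estimate with constant $1$.

For a lattice seminorm $\mu$, let
\[
\mu^\sharp(z)=\sup\Bigl(\sum_s\mu(z\chi_{A_s})^2\Bigr)^{1/2},
\]
the supremum being over all finite families of disjoint finite sets $A_s$. This
operation is monotone and subadditive in $\mu$, and it fixes $\|\cdot\|_2$. By
Minkowski's inequality, it preserves upper $p$-estimates with constant $1$ for
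$p\le2$. Let $Z$ consist of all sequences for which $\|z\|_Z=\nu^\sharp(z)$ is
finite. Then (i) holds, $\|e_\alpha\|_Z=1$, and $\|\cdot\|_2\le\|\cdot\|_Z$. The
lower estimate shows that the tails of each $z\in Z$ tend to $0$, so $(e_\alpha)$
is a basis. We prove (ii) in two steps.

\emph{Step 1.} Let $j$ be even, let $\#K=L_j$, and put
$y=L_j^{-1/p_j}\sum_{k\in K}z_k$. Write
$\mu_j=\sup\{\nu_i:i\text{ even},\ i\ne j\}$. We claim that
\begin{equation}\label{eq:avg}
\mu_j^\sharp(y)\le2L_{j-1}\theta_j\qquad\text{and}\qquad\|y\|_Z\le2 .
\end{equation}
The upper estimates give $\nu_j^\sharp(y)\le1$, $\nu_{>j}^\sharp(y)\le\theta_j$ and
$\|y\|_2\le\theta_j$. Since $\mu_j\le L_{j-1}\|\cdot\|_2+\nu_{>j}$, the first
inequality follows. For odd $d<j$, we have $\nu_d\le\nu_j+L_d\mu_j$. Thus
$\nu\le\nu_j+L_{j-1}\mu_j+\nu_{>j}$, and \eqref{eq:L} gives the second inequality.

\emph{Step 2.} Let $d$ be odd, and put $L=L_d$. Choose disjoint sets
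$K_1,\dots,K_L$ successively such that the sets $F_l=\{\alpha_k:k\in K_l\}$ form a
$d$-special sequence. Let $y_l$ be the vector from Step~1 for $j_l$ and $K_l$, and
put $y=\sum_ly_l$. For a finite set $A$, write
\[
\beta(A)=\max_l\nu(y_l\chi_A),\qquad\gamma(A)=\sum_l\mu_{j_l}(y_l\chi_A).
\]
For even $i$, at most one $j_l$ equals $i$, so
$\nu_i(y\chi_A)\le\beta(A)+\gamma(A)$. For odd $i<d$, it follows that
$\nu_i(y\chi_A)\le L_{d-1}(\beta(A)+\gamma(A))$.

To estimate $\nu_d(y\chi_A)$, let $(F_t')$ be any $d$-special sequence, with
associated even integers $j_t'$. Consider
\[
\sum_{t,l}\|y_l\chi_{A\cap F_t'}\|_{p_{j_t'}} .
\]
The terms with $j_t'\ne j_l$ contribute at most $L\gamma(A)$. If $j_t'=j_l$, then
$t=l$ and $F_s'=F_s$ for all $s<l$, since $\sigma$ is injective. If also
$F_l'=F_l$, the term vanishes by the hypothesis on $(z_k)$. At most one term
remains, and it is bounded by $\beta(A)$. Altogether,
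\[
\nu(y\chi_A)\le L_{d-1}\beta(A)+L\gamma(A)+\nu_{>d}(y\chi_A).
\]
We apply this to disjoint sets $A_s$ and take $\ell^2$-norms over $s$. Using
\eqref{eq:avg}, \eqref{eq:L} and $L\le L_{j_l-1}$, we obtain
\[
\|y\|_Z\le2L_{d-1}L^{1/2}+2\sum_lL_{j_l-1}^2\theta_{j_l}+2L^{1/p_{d+1}}
\le5L_{d-1}L^{1/p_{d+1}} .
\]
Put $c_k=L^{-1/p_d}L_{j_l}^{-1/p_{j_l}}$ for $k\in K_l$, and $c_k=0$ otherwise. Then
\[
\nu_d\Bigl(\sum_kc_ke_{\alpha_k}\Bigr)\ge1,\qquad
\Bigl\|\sum_kc_kz_k\Bigr\|_Z\le5\cdot4^{-d},\qquad
\|c\|_{3/2}\le L^{2/3-1/p_d}\le4^{-d}.
\]
It remains to take $d$ large and to normalize.
\end{proof}

\section{The rearrangement-invariant space}

\subsection{Definition of the norm}
Let $\Omega$ and $q$ be as in Theorem~\ref{thm:C}. We may assume that $q\le3$. Put
$q'=q/(q-1)$ and $\tau=\frac12-\frac1q=\frac1{q'}-\frac12$. Fix an integer $b\ge4$
with $b^\tau\ge2$, and set
\[
m_j=b^{-j^2},\quad q_0=q\quad\text{if }\Omega=[0,1),\qquad\qquad
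m_j=b^{j^2},\quad q_0=q'\quad\text{if }\Omega=\N .
\]
In both cases, $\|\cdot\|_2\le\|\cdot\|_{q_0}$, and $L^{q_0}(\Omega)$ has type $3/2$.
For $j,R\in\N$ and $x\in L^2(\Omega)$, define
\begin{align*}
G_j&=\{g:\|g\|_\infty\le m_j^{-1/2},\ \|g\|_{q'}\le m_j^\tau\},\\
\lambda_{j,R}(x)&=\sup\{\langle g,x\rangle:g\in RG_j,\ \|g\|_2\le1\},
\qquad\lambda_j=\lambda_{j,1}.
\end{align*}
By H\"older's inequality, $\|g\|_2\le1$ and $\|g\|_q\le m_j^{-\tau}$ for $g\in G_j$.
Each $\lambda_{j,R}$ is an r.i.\ lattice norm, and
$\lambda_j\le\lambda_{j,R}\le R\lambda_j$. It satisfies a lower $q$-estimate with
constant $1$, because its defining set is solid and closed under
$\ell^{q'}$-convex combinations of disjoint elements.

Pairing $L^q$ with $L^{q'}$ gives
\begin{equation}\label{eq:orth}
|\langle g,g'\rangle|\le2^{-j-l}\quad(g\in G_j,\ g'\in G_l,\ j\ne l),
\qquad\lambda_j(x)\le2^{-j}\|x\|_{q_0}.
\end{equation}
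In particular, $\|\sum_ja_jg_j\|_2^2\le2\sum_ja_j^2$ whenever $g_j\in G_j$. By
duality,
\begin{equation}\label{eq:bessel}
\sum_j\lambda_j(x)^2\le2\|x\|_2^2 .
\end{equation}

Fix a bijection $(n,v)\mapsto j(n,v)$ from $\N^2$ onto $\N$. Let
$(w_i,R_i)_{i\in\N}$ enumerate all pairs consisting of a weight in $\mathcal W$ and
an eventually constant sequence of positive integers. Put
$\gamma_i=2^{-i}/(\|w_i\|_\infty\|R_i\|_\infty)$ and
\begin{equation}\label{eq:N}
N_{n,i}(x)=\gamma_i\Bigl(\sum_vw_i(v)^2\lambda_{j(n,v),R_i(v)}(x)^2\Bigr)^{1/2}.
\end{equation}
Since $w_i$ is a null sequence, \eqref{eq:bessel} shows that for fixed $i$,
\emph{the series converges uniformly in $n$ and in $\|x\|_2\le1$}. We identify the
pairs $\alpha=(n,i)$ with the coordinates of $Z$.

\begin{dfn}
Put $\Phi(x)=(N_\alpha(x))_\alpha$. The space $X$ consists of all
$x\in L^2(\Omega)$ with $\Phi(x)\in Z$, and
\[
\|x\|_X=\|x\|_2+\|\Phi(x)\|_Z .
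\]
\end{dfn}

The unit ball of $X$ is closed in $L^2$, so $X$ is complete. Its norm is an r.i.\
lattice norm. We have $\|\Phi(x)\|_Z\le\|\Phi(x)\|_1\le\sum_j\lambda_j(x)$, so
\eqref{eq:orth} yields
\begin{equation}\label{eq:Xbounds}
\|x\|_X\le2\|x\|_{q_0},\qquad\text{and}\qquad\|g\|_X\le3\quad\text{for }g\in G_j .
\end{equation}
By Minkowski's inequality, each $N_\alpha$ satisfies a lower $q$-estimate with
constant $1$. Thus, $\Phi(\sum x_s)\ge(\sum\Phi(x_s)^q)^{1/q}$ for disjoint $x_s$.
A Banach lattice with a lower $2$-estimate is $q$-concave
\cite[Theorem~1.f.7]{LT}. Applying this to $Z$, we see that $X$ satisfies a lower
$q$-estimate.

\subsection{Asymptotic behavior of operators}
We begin with a subsequence splitting argument of Kadec--Pe{\l}czy\'nski type.

\begin{lem}\label{lem:split}
Let $(x_k)$ lie in the unit ball of $X$, let $(\alpha_k)$ be distinct indices, and
let $\eta>0$. After passing to a subsequence, there are $\tilde x_k\in X$ with
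$\|x_k-\tilde x_k\|_X\le\eta$, disjoint finite sets $I_k\ni\alpha_k$, and a constant
$C$ such that for every finitely supported $c\ge0$,
\[
\E\Bigl\|\sum_k\varepsilon_kc_k\tilde x_k\Bigr\|_X
\le\Bigl\|\sum_kc_k\Phi(x_k)\chi_{I_k}\Bigr\|_Z+C\|c\|_{3/2}.
\]
\end{lem}

\begin{proof}
Write $x^{[t]}=x\chi_{\{1/t\le|x|\le t\}}$. If $\|x\|_2\le1$, then
\begin{equation}\label{eq:trunc}
\|x^{[t]}\|_{q_0}^{q_0}\le t^{|q_0-2|}\qquad\text{and}\qquad
\lambda_j(x-x^{[t]})\le m_j^{-1/2}t^{-1}+m_j^\tau t^{-2\tau}.
\end{equation}
For the second inequality, we estimate $x\chi_{\{|x|>t\}}$ in $L^1$ and
$x\chi_{\{|x|<1/t\}}$ in $L^q$.

We may assume that $\beta(s,t)=\lim_k\|x_k^{[t]}-x_k^{[s]}\|_X$ exists for all
positive integers $s<t$. There is an $s$ such that $\beta(s,t)<\eta$ for all $t>s$.
Otherwise, some $x_k$ would have arbitrarily many disjoint restrictions of norm at
least $\eta/2$, contrary to the lower $q$-estimate. Passing to a subsequence, we
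find $t_k\to\infty$ with $\|x_k^{[t_k]}-x_k^{[s]}\|_X\le\eta$. Put
\[
y_k=x_k^{[s]},\qquad y_k'=x_k-x_k^{[t_k]},\qquad\tilde x_k=y_k+y_k' .
\]
By \eqref{eq:trunc}, the sequence $(y_k)$ is bounded in $L^{q_0}$. This space has
type $3/2$, so \eqref{eq:Xbounds} gives
$\E\|\sum\varepsilon_kc_ky_k\|_X\le C'\|c\|_{3/2}$.

By \eqref{eq:trunc} and the uniform convergence in \eqref{eq:N}, the vectors
$\Phi(y_k')$ tend to $0$ coordinatewise. A gliding hump argument gives a further
subsequence and disjoint finite intervals $I_k\ni\alpha_k$ with
$\|\Phi(y_k')\chi_{\N\setminus I_k}\|_Z\le2^{-k}$. Since $\Phi$ is sublinear and
$\Phi(y_k')\le\Phi(x_k)$, we conclude that
\[
\E\Bigl\|\sum_k\varepsilon_kc_ky_k'\Bigr\|_X
\le\|c\|_2+\Bigl\|\sum_kc_k\Phi(x_k)\chi_{I_k}\Bigr\|_Z+\|c\|_\infty.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:refl}
The space $X$ is reflexive and separable. The dyadic step functions (if
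$\Omega=[0,1)$) or the finitely supported sequences (if $\Omega=\N$) are dense in
$X$.
\end{cor}

\begin{proof}
In the situation of Lemma~\ref{lem:split}, the upper estimate in $Z$ gives
\[
\E\Bigl\|\sum_{k\le L}\varepsilon_kx_k\Bigr\|_X\le\eta L+L^{1/p_1}+CL^{2/3}.
\]
As $\eta$ is arbitrary, $X$ does not contain $\ell^1$. Because of the lower
$q$-estimate, it does not contain $c_0$. A Banach lattice containing neither space
is reflexive \cite[Theorem~1.c.5]{LT}. In particular, the norm of $X$ is order
continuous. Together with \eqref{eq:Xbounds}, this gives the remaining assertions.
\end{proof}

\begin{pro}\label{pro:rigid}
Let $T\in\B(X)$, let $(x_k)$ be bounded in $X$, and let $(\alpha_k)$ be distinct
indices. Then
\[
\limsup_{k\to\infty}\bigl(N_{\alpha_k}(Tx_k)-\|T\|N_{\alpha_k}(x_k)\bigr)\le0 .
\]
\end{pro}

\begin{proof}
We may assume that $\|T\|=1$ and $\|x_k\|_X\le1$. If the assertion fails, then
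after passing to a subsequence, there are $a\ge0$ and $\eta>0$ with
\[
N_{\alpha_k}(x_k)\le a\qquad\text{and}\qquad N_{\alpha_k}(Tx_k)\ge a+2\eta,
\qquad k\in\N .
\]
Apply Lemma~\ref{lem:split}. Then $N_{\alpha_k}(T\tilde x_k)\ge a+\eta$. Choose
$\eta'>0$ with $(1+C)\eta'<\eta$. Let $c$ be given by Proposition~\ref{pro:Z}(ii) for
$\eta'$ and the vectors $z_k=\Phi(x_k)\chi_{I_k\setminus\{\alpha_k\}}$. Put
$x_\varepsilon=\sum_k\varepsilon_kc_k\tilde x_k$. Lemma~\ref{lem:split} gives
\[
\E\|x_\varepsilon\|_X\le a+\eta'+C\eta'<a+\eta .
\]
On the other hand, $\E(\varepsilon_kTx_\varepsilon)=c_kT\tilde x_k$, so
$\E N_{\alpha_k}(Tx_\varepsilon)\ge c_k(a+\eta)$ for every $k$. Hence
\[
\E\|Tx_\varepsilon\|_X\ge\|\E\Phi(Tx_\varepsilon)\|_Z
\ge(a+\eta)\Bigl\|\sum_kc_ke_{\alpha_k}\Bigr\|_Z=a+\eta .
\]
This contradicts $\|T\|=1$.
\end{proof}

\subsection{The projections}
Choose disjoint sets $\Omega_j$ of measure $m_j$, contained in $[\frac12,1)$ or in
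the odd integers, respectively. The functions $f_j=m_j^{-1/2}\chi_{\Omega_j}$ are
orthonormal, and $f_j\in G_j$. For $x\in L^2(\Omega)$, define $a_n(x)\in\ell^2$ by
$a_n(x)(v)=\langle x,f_{j(n,v)}\rangle$. For $M\subset\N$, put
\[
P_Mx=\sum_{n\in M}\sum_v\bigl(Pa_n(x)\bigr)(v)\,f_{j(n,v)} .
\]
This is an orthogonal projection on $L^2(\Omega)$.

\begin{lem}\label{lem:PM}
The projection $P_M$ is bounded on $X$, with norm at most $2$.
\end{lem}

\begin{proof}
Write $y=P_Mx=\sum_jy_jf_j$. By \eqref{eq:orth},
\[
\lambda_{j,R}(y)\le|y_j|+R\lambda_j(y-y_jf_j)\le|y_j|+R2^{-j}\|x\|_2 .
\]
Moreover, $|a_n(x)(v)|\le\lambda_{j(n,v)}(x)$. So Lemma~\ref{lem:weights}(i) gives
\[
\gamma_i\|w_iPa_n(x)\|_2\le2\gamma_i\|w_ia_n(x)\|_2\le2N_{n,i}(x).
\]
It follows that
\[
N_{n,i}(y)\le2N_{n,i}(x)+2^{-i}\|x\|_2\sum_v2^{-j(n,v)} .
\]
The sum of the last term over all $(n,i)$ is $\|x\|_2$. Thus
$\|\Phi(y)\|_Z\le2\|\Phi(x)\|_Z+\|x\|_2$, which proves the lemma.
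\end{proof}

\section{A representation of $\B(X)$ on Hilbert space}\label{sec:rep}

Fix a free ultrafilter $\U$ on $\N$. Let $\mathscr K$ be the ultrapower of
$L^2(\Omega)$ along $\U$, which is a Hilbert space. For $v\in\N$, put
\[
\mathbf G_v=\{(g_n)_\U:g_n\in G_{j(n,v)}\text{ for all }n\}.
\]
This set is convex and symmetric. It is also closed: if $(x_n)_\U$ lies in its
closure, then $\lim_\U\operatorname{dist}(x_n,G_{j(n,v)})=0$. Let $\sH_v$ be the
closed linear span of $\mathbf G_v$, with orthogonal projection $Q_v$. By
\eqref{eq:orth}, these subspaces are mutually orthogonal. Put
$\sH=\bigoplus_v\sH_v$. A bounded sequence $\phi$ acts on $\sH$ as
$\sum_v\phi(v)Q_v$. In the same way, $\Theta$ acts as a unitary operator on
$\sH\otimes\C^2$.

For a bounded sequence $(x_n)$ in $X$, let $[x_n]$ be the orthogonal projection of
$(x_n)_\U$ onto $\sH$. By \eqref{eq:Xbounds}, the vectors of this form include every
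$\mathbf G_v$, so they form a dense subspace of $\sH$. For $\xi\in\sH$, put
\[
\Lambda_{v,R}(\xi)=\sup\{\langle g,\xi\rangle:g\in R\mathbf G_v,\ \|g\|\le1\}.
\]
Then $\Lambda_{v,R}(\xi)$ increases to $\|Q_v\xi\|$ as $R\to\infty$. Also,
\begin{equation}\label{eq:limit}
\Lambda_{v,R}([x_n])=\lim_\U\lambda_{j(n,v),R}(x_n).
\end{equation}
For ``$\ge$'', choose almost optimal functions $g_n$ on the right. For ``$\le$'',
replace a representative $(g_n)$ of $g$ by $(g_n/\max(1,\|g_n\|_2))$.

\begin{pro}\label{pro:pi}
The formula $\pi(T)[x_n]=[Tx_n]$ defines a unital homomorphism
$\pi\colon\B(X)\to\B(\sH)$. For every $T\in\B(X)$, the following holds:
\begin{enumerate}[(i)]
\item If $\phi$ is a bounded real sequence with $\|e^\phi Pe^{-\phi}\|<2$, then
$\|e^\phi\pi(T)e^{-\phi}\|\le\|T\|$.
\item If $v\ne v'$, there is a constant $C$ such that
$\|Q_{v'}\pi(T)\xi\|\le C\Lambda_{v,1}(\xi)$ for all $\xi\in\sH_v$.
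\end{enumerate}
\end{pro}

\begin{proof}
Fix $i$, and apply Proposition~\ref{pro:rigid} with $\alpha_n=(n,i)$. Since the
series in \eqref{eq:N} converges uniformly, we can take the limit along $\U$ term
by term, using \eqref{eq:limit}. After cancelling $\gamma_i$, we obtain
\begin{equation}\label{eq:key}
\sum_vw(v)^2\Lambda_{v,R(v)}([Tx_n])^2
\le\|T\|^2\sum_vw(v)^2\Lambda_{v,R(v)}([x_n])^2
\end{equation}
for every $w\in\mathcal W$ and every eventually constant $R$.

Taking constant sequences $R\to\infty$ gives
$\|w\cdot[Tx_n]\|\le\|T\|\|w\cdot[x_n]\|$. By Lemma~\ref{lem:weights}(ii) and
dominated convergence, we may replace $w$ by $e^\phi$ for any $\phi$ as in (i). The
case $\phi=0$ shows that $\pi(T)$ is well defined and bounded. It is then clear
that $\pi$ is a unital homomorphism, and (i) follows.

For (ii), we may assume that $\xi$ lies in the linear span of $\mathbf G_v$. Fix
$w\in\mathcal W$. Apply \eqref{eq:key} with $R(v)=1$ and $R=R_0$ elsewhere, and let
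$R_0\to\infty$. This gives (ii) with $C=\|T\|w(v)/w(v')$.
\end{proof}

The next lemma adapts the proof of Grothendieck's theorem that closed subspaces of
$L^2[0,1]$ consisting of bounded functions are finite-dimensional. It is here that
the $L^\infty$-bound in the definition of $G_j$ is essential.

\begin{lem}\label{lem:compact}
If $T\in\B(X)$ and $v\ne v'$, then $S=Q_{v'}\pi(T)Q_v$ is compact.
\end{lem}

\begin{proof}
By Proposition~\ref{pro:pi}(ii) and the bipolar theorem, $S^*$ maps the unit ball
into $C\mathbf G_v$. If $S$ is not compact, then $S^*$ is bounded below on an
infinite-dimensional subspace. So there is a $c>0$ with the following property: for
every $d$, there are orthonormal vectors $g_1,\dots,g_d$ such that
$c\sum_ia_ig_i\in\mathbf G_v$ whenever $\|a\|_2=1$.

Fix $d$. Write $g_i=(g_{i,n})_\U$ and $s_n=(\sum_ig_{i,n}^2)^{1/2}$, so that
$\lim_\U\|s_n\|_2^2=d$. Let $\mathcal N$ be a finite subset of the unit sphere of
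$\mathbb R^d$ which contains $d^{-1/2}\{\pm1\}^d$ and satisfies
$\max_{a\in\mathcal N}|\langle a,t\rangle|\ge\frac12\|t\|_2$ for all $t$. For each
$a\in\mathcal N$, represent $c\sum_ia_ig_i$ by functions $b_n^a\in G_{j(n,v)}$. Put
\[
\varphi_n=\max_{a\in\mathcal N}|b_n^a|,\qquad
\psi_n=\sqrt d\;\E\bigl|b_n^{\varepsilon/\sqrt d}\bigr| .
\]
With $m=m_{j(n,v)}$, we have $\|\varphi_n\|_\infty\le m^{-1/2}$ and
$\|\psi_n\|_{q'}\le\sqrt d\,m^\tau$. By the choice of $\mathcal N$ and Khintchine's
inequality,
\[
\tfrac c2s_n\le\min(\varphi_n,\psi_n)+o_n\qquad\text{pointwise, where }
\lim_\U\|o_n\|_2=0 .
\]
Since $\tau q'=1-q'/2$, we obtain
\[
\frac{c^2}4d\le\lim_\U\|\varphi_n\|_\infty^{2-q'}\|\psi_n\|_{q'}^{q'}\le d^{q'/2}.
\]
This fails for large $d$, because $q'<2$.
\end{proof}

\begin{pro}\label{pro:commute}
Let $\psi$ be a bounded real sequence such that $[\psi,P]$ is compact. Then
$[\psi,\pi(T)]$ is compact for every $T\in\B(X)$. In particular, $[\Theta,\pi(T)]$
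is compact.
\end{pro}

\begin{proof}
Write $S=\pi(T)$. Suppose first that $\phi$ is a bounded real sequence with
$\|e^{\pm\phi}Pe^{\mp\phi}\|<2$. On the complexification of $\sH$, the entire
function $z\mapsto e^{z\phi}Se^{-z\phi}$ is bounded on the strip
$|\operatorname{Re}z|\le1$. By Proposition~\ref{pro:pi}(i), its norm is at most
$\|T\|$ on the boundary of the strip. The three lines theorem and Cauchy's estimate
at $0$ give $\|[\phi,S]\|\le\|T\|$.

Now fix $k\in\N$, and put $\phi_j=k(1-u_j)\psi$. By \eqref{eq:u} and the compactness
of $[\psi,P]$, we have $\|[\phi_j,P]\|\to0$. Hence
\[
\|e^{\pm\phi_j}Pe^{\mp\phi_j}-P\|\le e^{2k\|\psi\|_\infty}\|[\phi_j,P]\|\to0 .
\]
Therefore $\|[(1-u_j)\psi,S]\|\le\|T\|/k$ for all large $j$. As $k$ is arbitrary,
\begin{equation}\label{eq:conv}
[u_j\psi,S]\to[\psi,S]\qquad\text{in norm.}
\end{equation}

The case $\psi=1$ shows that $\|[u_j,S]\|\to0$. Thus $Q_vS=\lim_jQ_vSu_j$ and
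$SQ_v=\lim_ju_jSQ_v$ in norm. By Lemma~\ref{lem:compact}, the operators
$Q_vS(I-Q_v)$ and $(I-Q_v)SQ_v$ are compact, and so is their difference $[Q_v,S]$.
Since $u_j\psi$ is finitely supported, $[u_j\psi,S]$ is compact. Now apply
\eqref{eq:conv}. The last assertion follows from Proposition~\ref{pro:P}(i).
\end{proof}

\begin{dfn}
Let $Q$ be a projection on $X$. We denote by $\ind_\U Q$ the Fredholm index of
$\pi(Q)\Theta$, regarded as an operator on $\pi(Q)(\sH)\otimes\C^2$.
\end{dfn}

This operator is indeed Fredholm: by Proposition~\ref{pro:commute},
$\pi(Q)\Theta^{-1}$ is an inverse modulo compact operators.

\begin{pro}\label{pro:index}
Let $Q$ and $Q'$ be projections on $X$, and let $M\subset\N$.
\begin{enumerate}[(i)]
\item $\ind_\U I_X=0$ and $\ind_\U(I_X-Q)=-\ind_\U Q$.
\item If $Q(X)$ and $Q'(X)$ are isomorphic, then $\ind_\U Q=\ind_\U Q'$.
\item $\ind_\U P_M=-2$ if $M\in\U$, and $\ind_\U P_M=0$ otherwise.
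\end{enumerate}
\end{pro}

\begin{proof}
(i) The operator $\Theta$ is invertible, and it is a compact perturbation of the
direct sum of its compressions by $\pi(Q)$ and $I-\pi(Q)$.

(ii) There are $A,B\in\B(X)$ with $A=QAQ'$, $B=Q'BQ$, $AB=Q$ and $BA=Q'$. So
$\pi(B)$ maps the range of $\pi(Q)$ isomorphically onto the range of $\pi(Q')$. By
Proposition~\ref{pro:commute}, it intertwines the two compressions of $\Theta$
modulo compact operators.

(iii) Define an isometry $J\colon\ell^2\to\sH$ by
$Ja=(\sum_va(v)f_{j(n,v)})_\U$. Then $Je_v\in\sH_v$, so $J\Theta=\Theta J$. Let
$\xi=(g_n)_\U$ with $g_n\in G_{j(n,v)}$. By \eqref{eq:orth}, the coefficients
$\langle g_n,f_l\rangle$, $l\ne j(n,v)$, have $\ell^2$-norm at most $2^{-j(n,v)}$.
Consequently,
\[
\Bigl\|P_Mg_n-\chi_M(n)\langle g_n,f_{j(n,v)}\rangle
\sum_{v'}(Pe_v)(v')f_{j(n,v')}\Bigr\|_2\to0 .
\]
If $M\in\U$, this means that
$\pi(P_M)\xi=\langle\xi,Je_v\rangle JPe_v=JPJ^*\xi$. Hence $\pi(P_M)=JPJ^*$, and
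Proposition~\ref{pro:P}(ii) gives the index $-2$. If $M\notin\U$, then
$\pi(P_M)=0$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Apply Proposition~\ref{pro:diag} with $\eta/3$ in place of $\eta$. If $E$ is an
infinite sum, let $c$ be a cluster point of $(c_k)$, and compress to the infinitely
many coordinates with $|c_k-c|\le\eta/3$. This proves the first assertion.

Since $AB=I_E$, we also have $\|A(I_E-T)B-(1-c)I_E\|\le\eta$. One of $|c|$ and
$|1-c|$ is at least $\frac12$. For $\eta<\frac12$, a Neumann series shows that $I_E$
factors through $T$ or $I_E-T$ with constant $(\frac12-\eta)^{-1}$. One of the two
alternatives occurs for arbitrarily small $\eta$, which gives the constant $2^+$.

If $T$ is a projection, it follows that its range or its kernel contains a
complemented copy of $E$. The sums satisfy $E\sim c_0(E)$ or $E\sim\ell^p(E)$, so
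they are primary by Pe{\l}czy\'nski's decomposition method~\cite{P}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $0<\eta<\delta/2$. Applying Lemma~\ref{lem:sign} to each $T_{kk}$, we obtain an
operator $T'=A'TB'$ with $\delta$-large positive diagonal, where
$\|A'\|\|B'\|\le1+\eta$. By Proposition~\ref{pro:diag}, there are contractions
$A,B$ such that $AT'B$ is within $2\eta$ of an operator $\diag(c_kI_{Y_k})$ with
$c_k\ge\delta$. Thus $AT'B$ is invertible, and $I_E$ factors through $T$ with
constant $(1+\eta)/(\delta-2\eta)$. Let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The space $X$ satisfies a lower $q$-estimate, and it is separable and reflexive by
Corollary~\ref{cor:refl}. By Proposition~\ref{pro:index}, the projections $P_\N$,
$I_X-P_\N$ and $I_X$ have indices $-2$, $2$ and $0$. Their ranges are therefore
pairwise non-isomorphic, which proves (i).

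For (ii), consider the spaces $X_M=\ker P_M$. Each contains the band of functions
supported in $[0,\frac12)$ or in the even integers, respectively. This band is
complemented and isomorphic to $X$. If $M\setminus M'$ is infinite, choose $\U$
containing this set. Then $\ind_\U(I_X-P_M)=2$ and $\ind_\U(I_X-P_{M'})=0$, so $X_M$
and $X_{M'}$ are not isomorphic. It remains to let $M$ run through an almost
disjoint family of infinite sets which has the cardinality of the continuum.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Let $\Omega=[0,1)$, and rescale the norm so that $\|\chi_{[0,1)}\|_X=1$. By
Corollary~\ref{cor:refl}, the mean-zero hyperplane $Y\sim X$ is a reflexive Haar
system Hardy space. So (i) follows from Theorems~\ref{thm:A} and~\ref{thm:C}.

The lower $q$-estimate gives $q_X\le q$. The dual $X^*$ is a separable r.i.\ space
with $p_{X^*}\ge q'>1$; see \cite[Section~2.b]{LT}. By reflexivity, $X^*$ is not
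primary either. This proves (ii). For (iii), take $\Omega=\N$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} A.~Acuaviva, \emph{Preservation of primariness under $\ell_1$-, $c_0$-,
and $\ell_\infty$-sums of Banach spaces}, arXiv:2606.26417.

\bibitem{AK} A.~Acuaviva and T.~Kania, \emph{Primariness and the primary
factorisation property}, arXiv:2605.21711.

\bibitem{AEO} D.~Alspach, P.~Enflo and E.~Odell, \emph{On the structure of separable
$\mathcal L_p$ spaces $(1<p<\infty)$}, Studia Math. 60 (1977), 79--90.

\bibitem{Ar} W.~Arveson, \emph{Notes on extensions of $C^*$-algebras}, Duke Math. J.
44 (1977), 329--355.

\bibitem{CL} P.~G.~Casazza and B.-L.~Lin, \emph{Projections on Banach spaces with
symmetric bases}, Studia Math. 52 (1974), 189--193.

\bibitem{C} L.~A.~Coburn, \emph{Singular integral operators and Toeplitz operators on
odd spheres}, Indiana Univ. Math. J. 23 (1973), 433--439.

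\bibitem{Da} W.~J.~Davis, \emph{Embedding spaces with unconditional bases}, Israel J.
Math. 20 (1975), 189--191.

\bibitem{Do} A.~Douady, \emph{Un espace de Banach dont le groupe lin\'eaire n'est pas
connexe}, Indag. Math. 27 (1965), 787--789.

\bibitem{GG} J.~L.~B.~Gamlen and R.~J.~Gaudet, \emph{On subsequences of the Haar
system in $L_p[0,1]$ $(1<p<\infty)$}, Israel J. Math. 15 (1973), 404--413.

\bibitem{G1} W.~T.~Gowers, \emph{A solution to Banach's hyperplane problem}, Bull.
London Math. Soc. 26 (1994), 523--530.

\bibitem{G2} W.~T.~Gowers, \emph{A solution to the Schroeder--Bernstein problem for
Banach spaces}, Bull. London Math. Soc. 28 (1996), 297--304.

\bibitem{GM} W.~T.~Gowers and B.~Maurey, \emph{Banach spaces with small spaces of
operators}, Math. Ann. 307 (1997), 543--568.

\bibitem{JMST} W.~B.~Johnson, B.~Maurey, G.~Schechtman and L.~Tzafriri,
\emph{Symmetric structures in Banach spaces}, Mem. Amer. Math. Soc. 19 (1979),
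no.~217.

\bibitem{LMMS} R.~Lechner, P.~Motakis, P.~F.~X.~M\"uller and Th.~Schlumprecht,
\emph{The space $L_1(L_p)$ is primary for $1<p<\infty$}, Forum Math. Sigma 10 (2022).

\bibitem{LS} R.~Lechner and T.~Speckhofer, \emph{Factorization in Haar system Hardy
spaces}, Ark. Mat. (2025); arXiv:2310.10572. Statement numbers refer to the arXiv
version.

\bibitem{LT} J.~Lindenstrauss and L.~Tzafriri, \emph{Classical Banach Spaces II},
Springer, 1979.

\bibitem{Ma} B.~Maurey, \emph{Sous-espaces compl\'ement\'es de $L^p$, d'apr\`es
P.~Enflo}, S\'eminaire Maurey--Schwartz 1974--1975.

\bibitem{MR} B.~Maurey and H.~P.~Rosenthal, \emph{Normalized weakly null sequence
with no unconditional subsequence}, Studia Math. 61 (1977), 77--98.

\bibitem{Mu} P.~F.~X.~M\"uller, \emph{Two remarks on primary spaces}, Math. Proc.
Cambridge Philos. Soc. 153 (2012), 505--523.

\bibitem{P} A.~Pe{\l}czy\'nski, \emph{Projections in certain Banach spaces}, Studia
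Math. 19 (1960), 209--228.

\bibitem{S} T.~Speckhofer, \emph{Dimension dependence of factorization problems: Haar
system Hardy spaces}, arXiv:2407.05187.

\bibitem{V} U.~Venugopalkrishna, \emph{Fredholm operators associated with strongly
pseudoconvex domains in $\C^n$}, J. Funct. Anal. 9 (1972), 349--373.

\bibitem{W} R.~Whitley, \emph{Projecting $m$ onto $c_0$}, Amer. Math. Monthly 73
(1966), 285--286.

\end{thebibliography}
\end{document}
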